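# Unit groups of unramified Galois extensions, and a converse to Hilbert's Theorem 94

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be any finite group. We prove that, modulo projective modules, every $\mathbb Z[G]$-lattice allowed by the Dirichlet–Herbrand theorem is the unit group of an unramified $G$-extension of number fields. This was known for $p$-groups. As a consequence we answer Ozaki's question on the Galois cohomology of units, for all finite groups and in all degrees. We also determine the capitulation kernels of unramified abelian extensions with any given Galois group.

## 1. Introduction

Throughout, "unramified" includes the infinite places, and $E_K$ is the unit group of a number field $K$. If $K/k$ is an unramified $G$-extension and $k$ has $r$ infinite places, the Dirichlet–Herbrand theorem gives
$$(\mathbb Q\otimes E_K)\oplus\mathbb Q\cong\mathbb Q[G]^r .$$
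Let $\mathcal L(G)$ be the class of $\mathbb Z[G]$-lattices $L$ such that $(\mathbb Q\otimes L)\oplus\mathbb Q$ is free over $\mathbb Q[G]$.

Following Ozaki [O2], consider these sets of isomorphism classes of abelian groups:

- $\mathcal H^i(G)$ consists of the Tate groups $\hat H^i(G,E_K)$, where $K/k$ is an unramified $G$-extension.
- $\mathfrak X^i(G)$ consists of the groups $\hat H^i(G,M)$, where $M$ is an extension of the augmentation ideal $I_G$ by a finite module.
- $\mathcal A(n)$ consists of the finite abelian groups killed by $n$.

The group $H^1(G,E_K)$ is the capitulation kernel $\ker(\mathrm{Cl}_k\to\mathrm{Cl}_K)$. Ozaki showed that $\mathcal H^i(G)\subseteq\mathfrak X^{i-2}(G)$, and asked whether equality holds for every finite group.

### Previous results

Ozaki [O2] proved equality for $p$-groups, and determined $\mathcal H^i(G)$ for such groups when $i=0,1,2,4$. Kataoka and Ozaki [KO] proved that, for a $p$-group $G$ with $p$ odd, every $\mathbb Z_p[G]$-lattice with the right character occurs as $E_K\otimes\mathbb Z_p$ up to free summands. Both results rest on the theorem that every finite $p$-group is the group of a $p$-class field tower [O1] (see also [HMR], [Ki]). For other groups, [KO] obtains an analogue, away from $2$, for $S$-units. There $S$ is chosen after the field, so as to remove the unwanted part of the class group.

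The set $\mathfrak X^{-1}(G)$ is the set of *transfer kernels* for $G$. Gruenberg and Weiss [GW2] showed that it is effectively computable. For abelian $G$ of order $n$ they proved [GW1] that
$$\mathfrak X^{-1}(G)=\{X\in\mathcal A(n): n\text{ divides }|X|\}.\tag{1}$$
The inclusion $\subseteq$ is Suzuki's generalization [Su] of Hilbert's Theorem 94.

### New results

**Theorem A.** *Let $G$ be a finite group and $L\in\mathcal L(G)$. There are an unramified $G$-extension of number fields $K/k$ and an exact sequence of $\mathbb Z[G]$-modules*
$$0\to P\to L\oplus\mathbb Z[G]^m\to E_K\to0$$
*with $P$ projective. One can take $k$ of arbitrarily large degree, and either totally real or totally imaginary.*

In particular $\hat H^i(G',E_K)\cong\hat H^i(G',L)$ for all $i$ and all subgroups $G'\le G$.

**Corollary B.** *One can choose $K/k$ and $n$ so that $E_K\otimes\mathbb Z_p\cong(L\otimes\mathbb Z_p)\oplus\mathbb Z_p[G]^n$ for all odd primes $p$ simultaneously. If $|G|$ is odd, one can also arrange that $E_K/\{\pm1\}\cong L\oplus P'$ with $P'$ projective.*

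**Theorem C.** *For every finite group $G$ and every $i\in\mathbb Z$,*
$$\mathcal H^i(G)=\mathfrak X^{i-2}(G)=\begin{cases}\mathcal A(|G|)&\text{if $i$ is even},\\ \mathfrak X^{-1}(G)&\text{if $i$ is odd}.\end{cases}$$
*In particular, every transfer kernel for $G$ is a capitulation kernel for $G$.*

With (1), this gives the converse of the theorems of Hilbert and Suzuki.

**Corollary D.** *Let $G$ be an abelian group of order $n$. A finite abelian group $X$ is the capitulation kernel of an unramified $G$-extension of number fields if and only if $nX=0$ and $n$ divides $|X|$.*

### Method

We start from an unramified extension about whose class group nothing is known, and correct its units by base change, one prime $p$ at a time. There are two difficulties.

First, the $p$-class field tower may be infinite. In §5 we make a base change after which the $p$-rank of the class group is small compared with the degree. In §6 a second base change makes the unit group equivalent, at $p$, to a prescribed finite-index subgroup of the old one.

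Second, a base change of $p$-power degree changes the $\ell$-class groups, for $\ell\ne p$, in a way we cannot control. We use non-Galois base changes, built from a special representation of a cover of $G$ (§3). For these, the new units are cohomologically trivial at every $\ell\neq p$, whatever happens to the class group (Lemma 4.3).

Several ingredients have precedents. Free summands of unit groups are central to [O1] and [HMR]. Lowering Selmer ranks by transverse local conditions comes from Mazur and Rubin [MR]. The genus theory in §6 follows the idea of Yahagi [Y]. Prescribed residue symbols of units and prescribed decomposition groups are used for $p$-groups by Kim [Ki].

## 2. Equivalence of modules at a prime

Let $\Gamma$ be a finite group. Write $A_p=A\otimes\mathbb Z_p$, and abbreviate "cohomologically trivial" to "c.t.". We use the following standard facts ([Se, Ch. IX], [CR]).

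- A c.t. lattice over $\mathbb Z[\Gamma]$ or $\mathbb Z_p[\Gamma]$ is projective.
- If $Q$ is c.t. and $L$ is a lattice, then $\mathrm{Hom}(L,Q)$ is c.t.
- Over $\mathbb Z_p[\Gamma]$ the Krull–Schmidt theorem holds, and the characters of the indecomposable projective modules are linearly independent.

A homomorphism of $\Gamma$-modules is a *$p$-equivalence* if it induces isomorphisms on all Tate cohomology groups of all $p$-subgroups. An example is $A\to A_p$. Let $\sim_p$ be the equivalence relation generated by $p$-equivalences.

For a finitely generated module $M$, let $\Omega^2M$ be the kernel of the first map in a presentation $\mathbb Z[\Gamma]^b\to\mathbb Z[\Gamma]^a\to M\to0$. It is a lattice, well defined up to free summands.

**Lemma 2.1.**

(a) *If $A\sim_pB$ and $D$ is normal in $\Gamma$, then $A^D\sim_pB^D$ as $\Gamma/D$-modules.*

(b) *Let $L$ be a lattice and $A$ a finitely generated module. If $L\sim_pA$, there is an exact sequence*
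$$0\to P\to L_p\oplus\mathbb Z_p[\Gamma]^m\to A_p\to0$$
*with $P$ projective. If $L\sim_pA$ for all $p$ dividing $|\Gamma|$, there is such a sequence over $\mathbb Z[\Gamma]$.*

*Proof.* Let $f:B\to C$ be a $p$-equivalence. Extend it to a surjection $B\oplus F\to C$ with $F$ free, and let $Q$ be the kernel. Then $Q_p$ is c.t.

(a) Since $H^1(D,Q_p)=0$, the sequence $0\to Q_p^D\to B_p^D\oplus F_p^D\to C_p^D\to0$ is exact. By Hochschild–Serre, $Q_p^D$ and $F_p^D$ are c.t. over $\Gamma/D$. So $B^D\to C^D$ is a $p$-equivalence.

(b) As $\mathrm{Hom}(L,Q_p)$ is c.t., $f$ induces an isomorphism on the $p$-part of $\hat H^0(\Gamma,\mathrm{Hom}(L,-))$. The effect of a map $L\to B$ on the Tate cohomology of $p$-subgroups depends only on the $p$-part of its class in $\hat H^0(\Gamma,\mathrm{Hom}(L,B))$. Transporting the class of $\mathrm{id}_L$ along a chain of $p$-equivalences therefore gives a $p$-equivalence $L\to A$.

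Under the second hypothesis, choose one map $L\to A$ whose class has the required $p$-part for every $p$. In either case, add a free module to make the map surjective. The kernel, tensored with $\mathbb Z_p$ in the first case, is a c.t. lattice. ∎

## 3. A representation of a cover of $G$

For $p$-groups, the next statement goes back to Scoppola's work on Frobenius–Wielandt complements [Sc]. Malestein and Putman [MP] give a closely related construction. We need it for all groups.

**Proposition 3.1.** *For every finite group $G$ there are a finite group $\Gamma$, a surjection $\Gamma\to G$ with kernel $D$, and a nonzero $\mathbb Q[\Gamma]$-module in which no element of $\Gamma\smallsetminus D$ fixes a nonzero vector.*

*Proof.* Write $G=\Phi/\Psi$ with $\Phi$ free of finite rank. Then $\Psi$ is also free of finite rank.

Let $\ell$ be a prime dividing $|G|$. Choose a power $n$ of $\ell$ with $n\ge\operatorname{rank}\Psi$, and put $\mathbb F=\mathbb F_{\ell^n}$. Consider the twisted polynomial ring over $\mathbb F$ with relations $ta=a^\ell t$ and $t^{n+1}=0$. Its elements $x=1+at+\cdots$ form a finite $\ell$-group $Q_\ell$, and $\lambda(x)=a$ defines a surjective homomorphism $Q_\ell\to\mathbb F$. Since $n$ is a power of the characteristic,
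$$x^n=1+(x-1)^n=1+N_{\mathbb F/\mathbb F_\ell}(a)\,t^n .$$
So if $\lambda(x)\ne0$, then $x^n$ generates the central subgroup $Z=1+\mathbb F_\ell t^n$. Such an $x$ fixes no nonzero vector in the nonzero module $V_\ell=\mathbb Q[Q_\ell]/\mathbb Q[Q_\ell]^Z$. Choose $\rho_\ell:\Psi\to Q_\ell$ such that $\lambda\rho_\ell$ is injective on $\Psi^{\rm ab}/\ell$.

Let $\Psi$ act on $V_0=\bigotimes_\ell V_\ell$ through the $\rho_\ell$. Let $\Gamma$ be the quotient of $\Phi$ by the normal core of $\bigcap_\ell\ker\rho_\ell$. This is a finite group which maps onto $G$ and acts on $\mathrm{Ind}_\Psi^\Phi V_0$.

Suppose $\gamma\in\Phi\smallsetminus\Psi$ fixes a nonzero vector of this module. Replacing $\gamma$ by a power, we may assume that it has prime order $\ell$ in $G$ and $\ell$-power order in $\Gamma$. The restriction of the module to $\Psi$ is a sum of conjugates of $V_0$. So, after conjugating $\gamma$, we may assume that $\gamma^\ell\in\Psi$ fixes a nonzero vector of $V_0$. For $q\ne\ell$ we have $\rho_q(\gamma^\ell)=1$, so $\gamma^\ell$ fixes a nonzero vector of $V_\ell$. Hence $\gamma^\ell$ is trivial in $\Psi^{\rm ab}/\ell$.

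However, $\langle\gamma,\Psi\rangle$ is free, so its map onto $\langle\gamma,\Psi\rangle/\Psi\cong\mathbb Z/\ell$ lifts to $\mathbb Z/\ell^2$. The lift restricts to a homomorphism $\Psi\to\ell\mathbb Z/\ell^2$ which is nonzero on $\gamma^\ell$. This is a contradiction. ∎

## 4. Twisted base change

### Notation

Fix $G$, and take $\Gamma$ and $D$ from Proposition 3.1. Choose a nonzero vector $e$ in the representation, and let $V=\mathbb Z[\Gamma]e$. Put $g=|\Gamma|$, and let $\Sigma$ be the set of primes dividing $|G|$.

In §§4–6, $K/k$ denotes a $\Gamma$-extension. Call it *good* if it is unramified and the primes of $\Sigma$ are unramified in $K/\mathbb Q$. Let $r(k)$ be the number of infinite places of $k$.

**Lemma 4.1.** *Good extensions exist with $r(k)$ arbitrarily large, and with $k$ totally real or totally imaginary as desired.*

*Proof.* Embed $\Gamma$ in $S_n$, with $n\geq2$. By weak approximation, choose a monic rational polynomial of degree $n$, with real roots and Galois group $S_n$, which is integral and separable modulo every prime in $\Sigma$ and every prime $\le n$. Its splitting field $K_0$ is totally real, tamely ramified, and unramified at $\Sigma$.

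Choose a second monic polynomial, of degree any multiple of $n!$, with all or none of its roots real. Require it to be integral and separable modulo the primes of $\Sigma$. Require it also to be Eisenstein at the primes ramified in $K_0$ and at one further prime. Let $k_1$ be generated by a root.

The further prime shows that $k_1$ and $K_0$ are linearly disjoint. By Abhyankar's lemma, $K=K_0k_1$ is unramified over $k_1$. Take $k=K^\Gamma$. ∎

From now on $K/k$ is good, $p\in\Sigma$, and $N\ge8$ is a power of $p$. Put
$$K_N=K(\mu_N),\qquad R=(\mathbb Z/N)[\Gamma],\qquad \Delta=V/NV .$$
The extension $K_N/K$ is totally ramified above $p$. Its group is $(\mathbb Z/N)^\times$, which is generated by two elements.

Let $\bar e$ be the image of $e$ in $\Delta$. Its conjugates generate $\Delta$, so it has order $N$. Let $\pi:R\to\Delta$ be the surjection $x\mapsto x\bar e$.

A finite prime $v$ of $k$ is *admissible* if it does not lie above $\Sigma$ and splits completely in $K_N$. For such $v$, the module
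$$\mathcal U_v=\prod_{w\mid v}\mathcal O_w^\times/\mathcal O_w^{\times N}$$
is free of rank one over $R$. Here $w$ runs over the primes of $K$ above $v$.

Fix a primitive $N$-th root of unity $\zeta$, and let $B\subset K^\times$ be a finitely generated subgroup. For $\sigma$ in the absolute Galois group $G_{K_N}$, define $\phi_\sigma:B\to\mathbb Z/N$ by $\sigma(b^{1/N})=\zeta^{\phi_\sigma(b)}b^{1/N}$. Kummer theory and Chebotarev's theorem give the following.

**(KC)** *The maps $\phi_\sigma$ are exactly the homomorphisms vanishing on $B\cap K_N^{\times N}$. Given $\sigma$ and a finite abelian extension $H/K$, there are infinitely many primes $w$ of $K$, lying over admissible primes, such that $\mathrm{Frob}_w=\sigma|_H$ and $\phi_\sigma$ is the restriction of a surjection $\mathcal O_w^\times\to\mathbb Z/N$.*

Indeed, take a prime with Frobenius $\sigma$ in a finite Galois extension of $k$ containing $HK_N(B^{1/N})$, and use the power residue symbol.

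### The construction

Let $C_K$ be the idèle class group.

**Lemma 4.2.** *Let $T$ be a finite set of admissible primes. For each $v\in T$ choose one prime $w\mid v$ and a homomorphism $\Theta_w:K_w^\times\to R$. Then there are an admissible prime $v_0\notin T$, a prime $w_0\mid v_0$, and a continuous $\Gamma$-homomorphism $\Theta:C_K\to R$ such that:*

- *$\Theta$ restricts to each given $\Theta_w$;*
- *$\Theta$ is unramified outside $T\cup\{v_0\}$ and trivial at the infinite places;*
- *$\Theta(\mathcal O_{w_0}^\times)=(\mathbb Z/N)\cdot1$.*

*Proof.* Taking the coefficient of $1$ identifies $\Gamma$-homomorphisms to $R$ with homomorphisms to $\mathbb Z/N$. The inverse sends $\theta$ to $x\mapsto\sum_\gamma\theta(\gamma^{-1}x)\gamma$. Each $\Theta_w$ extends uniquely to a $\Gamma$-homomorphism on $\prod_{w'\mid v}K_{w'}^\times$. So the data amount to characters $\theta_{w'}:K_{w'}^\times\to\mathbb Z/N$ at all primes $w'$ above $T$.

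Let $T'$ be a finite set of places of $K$ containing these primes, the infinite places, and generators of $\mathrm{Cl}_K$. Let $B$ be the group of $T'$-units. The character $\sum\theta_{w'}$ vanishes on $B\cap K_N^{\times N}$, because each $w'$ splits completely in $K_N$.

By (KC) there are a prime $w_0\notin T'$ over an admissible $v_0$, and a surjection $\theta_{w_0}:\mathcal O_{w_0}^\times\to\mathbb Z/N$, such that $\theta=\theta_{w_0}+\sum\theta_{w'}$ vanishes on $B$. Thus $\theta$ is a character of
$$\Big(\prod_{w\in T'}K_w^\times\times\prod_{w\notin T'}\mathcal O_w^\times\Big)\Big/B=C_K .$$
The corresponding $\Theta$ has the stated properties. ∎

The map $\pi\Theta:C_K\to\Delta$ is surjective and equivariant. Its class field $K'$ is Galois over $k$, and $\mathrm{Gal}(K'/K)=\Delta$.

By the Shafarevich–Weil theorem [AT, Ch. XV], the class of $\mathrm{Gal}(K'/k)$ in $H^2(\Gamma,\Delta)$ is the image of the fundamental class under $\pi\Theta$. It vanishes because $H^2(\Gamma,R)=0$. Hence
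$$\mathrm{Gal}(K'/k)\cong\Delta\rtimes\Gamma .$$
Let $k'$ be the fixed field of a complement $\Gamma$. We call $K'/k'$ a **$p$-twist** of $K/k$.

Since $K'=Kk'$, and $K'/K$ is unramified above $\Sigma$, the twist is again a good $\Gamma$-extension. The infinite places of $k$ split completely in $K'$. So $r(k')=|\Delta|\,r(k)$, and being totally real or totally imaginary is preserved.

The next lemma is what allows us to treat the primes independently.

**Lemma 4.3.** *For any $p$-twist and any prime $\ell\ne p$, the inclusion $E_K^D\to E_{K'}^D$ is an $\ell$-equivalence of $G$-modules.*

*Proof.* Put $\mathcal O=\mathbb Z_\ell[\mu_N]$, and decompose according to the characters $\eta$ of $\Delta$:
$$E_{K'}\otimes\mathcal O=(E_K\otimes\mathcal O)\oplus\bigoplus_{\eta\ne1}E_\eta .$$
Taking $D$-invariants gives
$$E_{K'}^D\otimes\mathcal O=(E_K^D\otimes\mathcal O)\oplus\bigoplus_{\omega}\Big(\bigoplus_{\eta\in\omega}E_\eta\Big)^D,$$
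where $\omega$ runs over the $D$-orbits of nontrivial characters. It suffices to show that every $\ell$-subgroup of $G$ permutes these orbits freely. The second term, restricted to that subgroup, is then induced from the trivial group.

If the action is not free, some $\eta\neq1$ is fixed by an element $\gamma\in\Gamma\smallsetminus D$ whose order $q$ is a power of $\ell$. By Proposition 3.1, $\gamma$ fixes no nonzero vector of $V$. So $1+\gamma+\dots+\gamma^{q-1}$ kills $V$, and hence $\Delta$. This gives $\eta^q=1$. Since $\Delta$ is a $p$-group, $\eta=1$, a contradiction. ∎

### Units and Galois groups

A group extension of $\Gamma$ by an abelian group $A$ has a class in $H^2(\Gamma,A)=\mathrm{Ext}^1_\Gamma(I_\Gamma,A)$. The middle term of the corresponding sequence $0\to A\to M\to I_\Gamma\to0$ is called its *splitting module*.

For a finite set $S$ of admissible primes, put
$$E_K(S)=\ker\Big(E_K\to\prod_{v\in S}\mathcal U_v\Big).$$
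Let $H_S$ be the maximal abelian $p$-extension of $K$ that is unramified outside $S$ and has inertia groups killed by $N$. In particular, $H_\emptyset$ is the Hilbert $p$-class field.

The following is [O2, Prop. 1] with a modulus.

**Lemma 4.4.** *If $M$ is the splitting module of $\mathrm{Gal}(H_S/k)\to\Gamma$, then $E_K(S)\sim_p\Omega^2M$.*

*Proof.* Let $\mathcal J$ be the group of idèles of $K$ that are units at all finite places and $N$-th powers above $S$. It is c.t., since $K/k$ is unramified and $S$ splits completely. The splitting module $\tilde C\supset C_K$ of the fundamental class is also c.t. [NSW, §III.1]. There is an exact sequence
$$0\to E_K(S)\to\mathcal J\to\tilde C\to M'\to0 .$$
By class field theory and the Shafarevich–Weil theorem, $M$ is the quotient of $M'$ by a finite submodule of order prime to $p$. Map a free presentation of $M'$ to the displayed sequence and to a free presentation of $M$. This gives $p$-equivalences $E_K(S)\leftarrow\Omega^2M'\to\Omega^2M$. ∎

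## 5. Making most of the unit group free

Put $\Lambda=\mathbb Z_p[\Gamma]$ and $d(K)=\dim_{\mathbb F_p}\mathrm{Cl}_K/p$. In this section, implied constants depend only on $\Gamma$ and $p$. In particular, they do not depend on $K$ or $N$.

**Proposition 5.1.** *Put $b=g(g+2)$. If $r(k)\ge g+b+3$, there is a $p$-twist with $d(K')=O(|\Delta|)$. For this twist,*
$$\frac{d(K')+1}{r(k')}=O\Big(\frac1{r(k)}\Big).$$

*Proof.* **Step 1: Selmer groups.** Let $W$ run over the simple $\mathbb F_p[\Gamma]$-modules. Put $W^*=\mathrm{Hom}(W,\mu_p)$ and $r=r(k)$. Fix a uniformizer $\varpi_v\in k_v$ at each finite prime.

For a finite set $S$ of admissible primes, define $\mathrm{Sel}_S(W)\subset H^1(k,W)$ by the following local conditions $\mathcal C_v$:

- At infinite $v$, take $\mathcal C_v=0$.
- At finite $v\notin S$, take the unramified classes.
- At $v\in S$, where $H^1(k_v,W)=\mathrm{Hom}(k_v^\times,W)$, take the homomorphisms that kill $\varpi_v$.

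Define $\mathrm{Sel}^*_S(W)\subset H^1(k,W^*)$ by the orthogonal conditions. The Greenberg–Wiles formula [NSW, (8.7.9)] states that
$$\frac{|\mathrm{Sel}_S(W)|}{|\mathrm{Sel}_S^*(W)|}=\frac{|H^0(k,W)|}{|H^0(k,W^*)|}\prod_v\frac{|\mathcal C_v|}{|H^0(k_v,W)|}.$$
Each finite place contributes $1$, and each infinite place contributes $|W|^{-1}$. Thus
$$\dim\mathrm{Sel}_S^*(W)\ge r-1.\tag{2}$$

The number $s_0=\sum_W\dim\mathrm{Sel}_\emptyset(W)$ does not depend on $N$. Choose $N\ge s_0$.

The group $\mathrm{Gal}(K_N/k)$ is generated by $g+2$ elements. So restriction to $K_N$ has kernel of dimension at most $b$, both on $H^1(k,W)$ and on $H^1(k,W^*)$.

**Step 2: lowering the dimensions.** Suppose $\dim\mathrm{Sel}_S(W_0)>b$ for some $W_0$. We find an admissible $v\notin S$ such that $\mathrm{Sel}_{S\cup\{v\}}(W)\subseteq\mathrm{Sel}_S(W)$ for all $W$, with strict inclusion for $W_0$.

Choose $y_0\in\mathrm{Sel}_S(W_0)$ with nonzero restriction to $K_N$. Take $\sigma\in G_{K_N}$ at random for Haar measure. The probability that $y_0(\sigma)=0$ is at most $1/2$.

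Let $Z_W\subset\mathrm{Hom}(G_{K_N},W^*)$ be the restriction of $\mathrm{Sel}_S^*(W)$. By (2), it has dimension at least $r-1-b$. Every nonzero $z\in Z_W$ is surjective, because its image is a submodule of the simple module $W^*$. Hence, for $0\ne x\in W$, evaluation at $x$ embeds $Z_W$ in $\mathrm{Hom}(G_{K_N},\mu_p)$.

The probability that $z(\sigma)(x)=1$ for all $z\in Z_W$ is therefore at most $p^{-(r-1-b)}$. There are at most $p^g$ pairs $(W,x)$, since $\sum_W\dim W\le g$. Also $p^{g-(r-1-b)}\le1/4$. So there is a $\sigma$ such that $y_0(\sigma)\ne0$ and evaluation at $\sigma$ maps $\mathrm{Sel}_S^*(W)$ onto $W^*$ for every $W$.

By Chebotarev's theorem, there is an admissible $v\notin S$ at which $y_0$ is nonzero and all the maps
$$\mathrm{Sel}_S^*(W)\to H^1_{\rm ur}(k_v,W^*)$$
are surjective.

Let $y\in\mathrm{Sel}_{S\cup\{v\}}(W)$. By global reciprocity, its localization $y_v$ is orthogonal to $H^1_{\rm ur}(k_v,W^*)$, and so is unramified. It also kills $\varpi_v$, so $y_v=0$. Thus $y\in\mathrm{Sel}_S(W)$, and $y\neq y_0$ when $W=W_0$. This proves the claim.

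Iterating from the empty set, we obtain $S$ with
$$|S|\le N,\qquad\dim\mathrm{Sel}_S(W)\le b\quad\text{for all }W.\tag{3}$$

**Step 3: the twist.** Apply Lemma 4.2 with $T=S$, $\Theta_w(\mathcal O_w^\times)=(\mathbb Z/N)\cdot1$ and $\Theta_w(\varpi_v)=0$. In the resulting extension $K'/K$, every prime above $v\in S$ has ramification index $N$, and $\varpi_v$ is a local norm there. The number of primes of $K'$ above $S$ is at most $|S|g|\Delta|/N\le g|\Delta|$.

Let $X$ be the quotient of $\mathrm{Cl}_{K'}/p$ by the classes of these primes. By Nakayama's lemma,
$$d(K')\le g|\Delta|+|\Delta|\dim X_\Delta .$$
It remains to show that $\dim X_\Delta=O(1)$.

Let $K''/K'$ be the class field of $X_\Delta$. It is Galois over $k$. Let $Y$ be the maximal elementary abelian quotient of $\mathrm{Gal}(K''/K)$, and let $Y_0$ be the quotient of $Y$ by the inertia groups above $v_0$. There is an exact sequence $H_2(\Delta,\mathbb F_p)\to X_\Delta\to Y$, and $\Delta$ has rank at most $g$. Hence
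$$\dim X_\Delta\le g^2+\dim Y\le g^2+g+\dim Y_0 .$$

The classes in $\mathrm{Hom}_\Gamma(Y_0,W)\subset H^1(K,W)^\Gamma$ are unramified outside $S$. They kill $\varpi_v$ at each prime above $v\in S$, because $K''$ and $K'$ have the same completions there.

By inflation–restriction, a subspace of codimension at most $\dim H^2(\Gamma,W)$ comes from $H^1(k,W)$. The preimages lie in $\mathrm{Sel}_S(W)$, since $K/k$ is unramified and is split at $S$ and at infinity. By (3), $\dim\mathrm{Hom}_\Gamma(Y_0,W)=O(1)$ for every simple $W$. So $Y_0$ has $O(1)$ generators over $\mathbb F_p[\Gamma]$, and $\dim Y_0=O(1)$. ∎

**Proposition 5.2.** *For every good $K/k$, the module $E=E_K\otimes\mathbb Z_p$ has a free direct summand of $\Lambda$-rank $r(k)-O(d(K)+1)$.*

*Proof.* Write $d=d(K)$. The module $M$ of Lemma 4.4, with $S=\emptyset$, has at most $d+g$ generators. So $L_1=\Omega^2M$ can be taken of rank $O(d+1)$. By Lemma 2.1(b), for every simple $W$,
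$$\mathrm{Ext}^2_\Lambda(E,W)\cong\mathrm{Ext}^2_\Lambda((L_1)_p,W),$$
and this space has dimension $O(d+1)$.

The torsion of $E$ has order at most $2$, because $p$ is unramified in $K$. So the same bound holds for $\mathrm{Ext}^2_\Lambda(\bar E,W)$, where $\bar E=E/\text{torsion}$.

Let $0\to Z\to P_1\to P_0\to\bar E\to0$ be the start of a minimal projective resolution. Then $\mathrm{Hom}_\Lambda(Z,W)=\mathrm{Ext}^2_\Lambda(\bar E,W)$, so $Z$ has rank $O(d+1)$. The $\mathbb Z_p$-dual of this sequence exhibits the dual of $\bar E$ as a second syzygy of the dual of $Z$. By Schanuel's lemma and Krull–Schmidt, $\bar E=Y\oplus P$, with $P$ projective and $Y$ of rank $O(d+1)$.

By Dirichlet–Herbrand, the character of $P$ differs from that of $\Lambda^{r(k)}$ by $O(d+1)$. The characters of the indecomposable projectives are linearly independent. So their multiplicities in $P$ and in $\Lambda^{r(k)}$ also differ by $O(d+1)$. Thus $\bar E$ has a free summand of the asserted rank, and it lifts to a summand of $E$. ∎

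## 6. Prescribing the units at one prime

**Theorem 6.1.** *Let $L\in\mathcal L(\Gamma)$ and $p\in\Sigma$. There is a number $r_0=r_0(\Gamma,L,p)$ with the following property. Every good $K/k$ with $r(k)\ge r_0$ can be transformed, by two successive $p$-twists, into an extension $K'/k'$ with $E_{K'}\sim_pL$.*

*Proof.* Implied constants may now also depend on $L$. Apply Proposition 5.1 and rename the result $K/k$. Write $r=r(k)$ and $d=d(K)$. By taking $r_0$ large, we can make $(d+1)/r$ smaller than any given positive constant.

Let $(\mathbb Q\otimes L)\oplus\mathbb Q\cong\mathbb Q[\Gamma]^s$. By Proposition 5.2 we can write
$$E=E_K\otimes\mathbb Z_p=E_0\oplus F,\qquad F\cong\Lambda^m,\qquad s\le r-m=O(d+1).$$
The modules $E_0$ and $L_p\oplus\Lambda^{r-m-s}$ have the same character. So $E_0$ has a finite-index submodule $U_0$ isomorphic to the latter. Put $U=U_0\oplus F$. Then $U\sim_pL$, and the finite group $E/U$ has $O(d+1)$ generators.

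Choose a new power $N\ge8$ of $p$ which kills $E/U$. We construct a twist with $E_{K'}\sim_pU$.

**Step 1: $U$ is defined by congruences.** We first check that $E_K\cap K_N^{\times N}=E_K^N$. Let $u$ lie in the left side. The group $H^1(\mathrm{Gal}(K_N/K),\mu_N)$ is killed by $2$, since the central element $-1$ acts by inversion. So $u^2=y^N$ for a unit $y$. This settles the case of odd $p$.

Let $p=2$, so that $u=\pm y^{N/2}$. The quadratic subextensions of $K(\mu_{2N})/K$ are generated by $\sqrt{-1}$, $\sqrt2$ and $\sqrt{-2}$, and all lie in $K_N$.

If the sign is minus, then $\zeta_{2N}\sqrt y\in K_N$. Thus $\sqrt y$ lies in $K(\mu_{2N})$, hence in $K_N$. This gives $\zeta_{2N}\in K_N$, which is false.

So the sign is plus, and $\sqrt y\in K_N$. As $y$ is a unit and $2$ is unramified in $K$, we get $y=\pm z^2$. Hence $u=z^N$, as required.

By (KC), every homomorphism $E_K\to\mathbb Z/N$ is therefore a residue symbol at infinitely many primes over admissible primes. Choose $t$ such homomorphisms, with $g\le t=O(d+1)$, whose extensions to $E$ have common kernel $U$. Repetitions and zero maps are allowed. Realize them over $t$ distinct admissible primes, forming a set $S_1$. Since $U$ is $\Gamma$-stable,
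$$E_K(S_1)\otimes\mathbb Z_p=U.\tag{4}$$

Put $H=H_{S_1}$ and $A=\mathrm{Gal}(H/K)$. The abelian group $A$ has generators $x_1,\dots,x_a$, where $a=d+gt=O(d+1)$.

**Step 2: auxiliary primes.** Put $n=a+g$. Since $(d+1)/r$ is small, we have $m\ge n+a+2$.

Regard $F/pF$ as a subspace of $K^\times/K^{\times p}$. The elements of $F/pF$ that become $p$-th powers in $HK_N$ form a subspace of $H^1(\mathrm{Gal}(HK_N/K),\mu_p)$. This subspace has dimension at most $a+2$. It therefore projects injectively to the sum of some $a+2$ of the $m$ summands $\mathbb F_p[\Gamma]$ of $F/pF$.

Choose $f_1,\dots,f_n$ among the remaining basis vectors of $F$. The elements $\gamma f_j$, for $\gamma\in\Gamma$ and $j\le n$, are then independent modulo $p$-th powers in $HK_N$.

We have $H\cap K_N=K$, by considering ramification above $p$. By Kummer theory over $HK_N$, we can thus choose $\sigma_1,\dots,\sigma_n\in G_{K_N}$ such that $\sigma_i|_H=x_i$ for $i\le a$, and
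$$\phi_{\sigma_i}(\gamma f_j)\equiv\begin{cases}1&\text{if }\gamma=1\text{ and }j=i,\\0&\text{otherwise}\end{cases}\pmod p .$$

Apply (KC) to obtain corresponding primes $w_i$, over distinct admissible primes $v_i\notin S_1$. Put
$$S_2=\{v_1,\dots,v_a\},\qquad S_3=\{v_{a+1},\dots,v_n\}.$$
Then $\mathrm{Frob}_{w_i}=x_i$ in $A$ for $i\le a$. Moreover,
$$F\to\prod_{v\in S_2\cup S_3}\mathcal U_v\quad\text{is surjective},\tag{5}$$
because it is surjective modulo $p$.

**Step 3: the twist.** Let $\alpha_1,\dots,\alpha_g$ generate the left ideal $\ker\pi\subset R$. Apply Lemma 4.2 with $T=S_1\cup S_2\cup S_3$ and the following data at the chosen primes.

- For $v\in S_1$, map $\mathcal O_w^\times$ onto $(\mathbb Z/N)\cdot1$, and map a uniformizer to an element $\gamma_v\in\Gamma\subset R$. Arrange that every element of $\Gamma$ occurs as some $\gamma_v$. This is possible because $t\ge g$.
- For $v\in S_2$, map $\mathcal O_w^\times$ onto $(\mathbb Z/N)\cdot1$, and map a uniformizer to $0$.
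- For $v=v_{a+j}\in S_3$, map $\mathcal O_w^\times$ onto $(\mathbb Z/N)\alpha_j$, and map a uniformizer to $0$.

Let $K'/k'$ be the resulting twist, and put $S=S_1\cup S_2\cup\{v_0\}$. The extension $K'/K$ is unramified outside $S$, since $\pi(\alpha_j)=0$. It has ramification index $N$ at every prime above $S$.

The inertia groups above $v_0$ generate $\Delta$, so $H\cap K'=K$. By Abhyankar's lemma, $HK'/K'$ is unramified.

We claim that
$$H_S=HK'.\tag{6}$$
The inclusion $\supseteq$ is clear. By class field theory and (4),
$$\mathrm{Gal}(H_S/H)=\mathrm{coker}\Big(U\to\prod_{v\in S_2\cup\{v_0\}}\mathcal U_v\Big).$$
Use $\Theta$ to identify each of these $\mathcal U_v$ with $R$. For $u\in U$, write $u_v$ for its image in $\mathcal U_v$. Since $\Theta$ kills global units, and $u$ is an $N$-th power above $S_1$, we have
$$\sum_{v\in S_2\cup\{v_0\}}u_v=-\sum_{v\in S_3}\Theta(u_v).$$
By (5), the components $u_v$ for $v\in S_2$ can be chosen arbitrarily. Independently of them, the right side can be made any element of $\ker\pi$. So the image of $U$ consists of all tuples whose sum lies in $\ker\pi$. The cokernel is therefore $R/\ker\pi=\Delta$, and (6) follows by comparing degrees.

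**Step 4: $HK'$ is the Hilbert $p$-class field of $K'$.** Let $X$ be the $p$-class group of $K'$, and let $H'/K'$ be the class field of $X_\Delta$. There is a central extension
$$1\to X_\Delta\to\mathrm{Gal}(H'/K)\to\Delta\to1 .$$
Commutators define an alternating pairing $\Delta\times\Delta\to X_\Delta$.

The decomposition groups above $S_1$ in $\mathrm{Gal}(H'/K)$ are abelian. Indeed, their inertia groups are tame of order $N$, and the residue fields have order $\equiv1\pmod N$. Their images in $\Delta$ are the groups $\langle\gamma\bar e,\gamma\gamma_v\bar e\rangle$, for $\gamma\in\Gamma$ and $v\in S_1$. So the pairing vanishes on every pair of conjugates of $\bar e$, and hence vanishes identically.

Thus $H'/K$ is abelian, and $H'\subseteq H_S$. Also $HK'\subseteq H'$, since $HK'$ is abelian over $K$ and unramified over $K'$. By (6),
$$H'=HK',\qquad X_\Delta\cong A .$$

For $i\le a$, choose a prime $w_i'$ of $K'$ above $w_i$. Its decomposition and inertia groups in $\Delta$ both equal $\langle\bar e\rangle$. So its class in $X$ is fixed by $\bar e$. Since the residue degree is $1$, this class maps to $x_i\in A$.

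By Nakayama's lemma, these classes generate $X$ over $\mathbb Z_p[\Delta]$. As $\Delta$ is abelian, $\bar e$ acts trivially on $X$. So do its conjugates in $\mathrm{Gal}(K'/k)$, and these generate $\Delta$. Therefore $X=X_\Delta$, as claimed.

**Conclusion.** Restriction gives an isomorphism $\mathrm{Gal}(HK'/k')\cong\mathrm{Gal}(H/k)$ of extensions of $\Gamma$ by $A$. Let $M$ be their common splitting module. Apply Lemma 4.4 to $K'/k'$ with the empty set, and to $K/k$ with $S_1$. Together with (4), this gives
$$E_{K'}\sim_p\Omega^2M\sim_pE_K(S_1)\sim_pU\sim_pL .\qquad∎$$

## 7. Proofs of the main results

**Proof of Theorem A.** Let $(\mathbb Q\otimes L)\oplus\mathbb Q\cong\mathbb Q[G]^s$. View $L$ as a $\Gamma$-lattice and put
$$\tilde L=L\oplus\ker(\mathbb Z[\Gamma]\to\mathbb Z[G])^{\oplus s}.$$
Then $\tilde L\in\mathcal L(\Gamma)$ and $\tilde L^D=L$.

By Lemma 4.1, choose a good $\Gamma$-extension, totally real or totally imaginary as desired, whose base field has large degree and at least $\max_{p\in\Sigma}r_0(\Gamma,\tilde L,p)$ infinite places. Twisting preserves these conditions. Apply Theorem 6.1 to $\tilde L$ for each $p\in\Sigma$ in turn, and call the final extension $\tilde K/k$.

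After the stage for $p$, the $D$-invariants of the unit group are $\sim_pL$, by Lemma 2.1(a). Every later twist is a $q$-twist with $q\ne p$. By Lemma 4.3, this property therefore persists.

Thus $K=\tilde K^D$ is an unramified $G$-extension of $k$ with $E_K\sim_pL$ for all $p$ dividing $|G|$. Lemma 2.1(b) gives the exact sequence. ∎

**Proof of Corollary B.** Take $k$ totally real, with $n=r(k)-s>0$. Then $K$ is totally real, so the torsion of $E_K$ is $\{\pm1\}$.

For odd $p$, the module $E_K\otimes\mathbb Z_p$ is a lattice, so the sequence of Theorem A splits after tensoring with $\mathbb Z_p$. The projective module $P_p$ has the character of a free module, and so is free. Krull–Schmidt gives the first assertion.

If $|G|$ is odd, then $\mathbb Z_2[G]$-lattices are determined by their characters. So $E_K/\{\pm1\}$ is locally isomorphic to $L\oplus\mathbb Z[G]^n$ at every prime. The Roiter–Jacobinski theorem [CR, §31] says that a local direct summand of a lattice is a direct summand, provided each of its rational constituents occurs strictly more often in the larger lattice. Hence $L$ is a summand of $E_K/\{\pm1\}$. The complement is locally free, and so projective. ∎

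**Proof of Theorem C.** Let $\mathcal Y^i$ be the set of groups $\hat H^i(G,L)$ with $L\in\mathcal L(G)$. A character computation shows that $\mathcal L(G)$ is stable under $\Omega^2$ and under $\mathbb Z$-duality. It is therefore also stable under the inverse shift $\Omega^{-2}$. So $\mathcal Y^i$ depends only on the parity of $i$.

If $M$ is an extension of $I_G$ by a finite module, then $\Omega^2M\in\mathcal L(G)$. Hence $\mathfrak X^i(G)\subseteq\mathcal Y^{i+2}=\mathcal Y^i$.

Conversely (compare [KO]), let $L\in\mathcal L(G)$, and choose a surjection $L\oplus\mathbb Z[G]^a\to I_G$. Its kernel is rationally free, so it contains a free submodule $F$ of finite index. Then $M=(L\oplus\mathbb Z[G]^a)/F$ is an extension of $I_G$ by a finite module, and it has the same Tate cohomology as $L$. Thus $\mathfrak X^i(G)=\mathcal Y^i$.

Theorem A and [O2, Prop. 1] now give
$$\mathcal Y^i\subseteq\mathcal H^i(G)\subseteq\mathfrak X^{i-2}(G)=\mathcal Y^i .$$

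It remains to identify the even case. Clearly $\mathfrak X^0(G)\subseteq\mathcal A(|G|)$. For $X\in\mathcal A(|G|)$ with trivial action, we have $\hat H^0(G,X\oplus I_G)=X$, as in [O2]. So equality holds. ∎

Corollary D is the case $i=1$ of Theorem C, combined with (1).

## References

[AT] E. Artin, J. Tate, *Class Field Theory*, Benjamin, 1968.

[CR] C. Curtis, I. Reiner, *Methods of Representation Theory*, Vol. I, Wiley, 1981.

[GW1] K. W. Gruenberg, A. Weiss, Capitulation and transfer kernels, *J. Théor. Nombres Bordeaux* 12 (2000), 219–226.

[GW2] K. W. Gruenberg, A. Weiss, Transfer kernels for finite groups, *J. Algebra* 300 (2006), 35–43.

[HMR] F. Hajir, C. Maire, R. Ramakrishna, On Ozaki's theorem realizing prescribed $p$-groups as $p$-class tower groups, *Algebra Number Theory* 18 (2024), 771–786.

[Ki] K.-S. Kim, Maximal unramified $p$-extensions with prescribed Galois groups: a quantitative refinement of Ozaki's theorem, arXiv:2609.22766.

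[KO] T. Kataoka, M. Ozaki, Construction of a $p$-extension of number fields whose unit group has prescribed Galois module structure, arXiv:2603.17395.

[MP] J. Malestein, A. Putman, Simple closed curves, finite covers of surfaces, and power subgroups of $\mathrm{Out}(F_n)$, *Duke Math. J.* 168 (2019); arXiv:1708.06486.

[MR] B. Mazur, K. Rubin, *Kolyvagin Systems*, Mem. Amer. Math. Soc. 168 (2004).

[NSW] J. Neukirch, A. Schmidt, K. Wingberg, *Cohomology of Number Fields*, 2nd ed., Springer, 2008.

[O1] M. Ozaki, Construction of maximal unramified $p$-extensions with prescribed Galois groups, *Invent. Math.* 183 (2011), 649–680.

[O2] M. Ozaki, On the abelian groups which occur as Galois cohomology groups of global unit groups, arXiv:1302.1255.

[Sc] C. M. Scoppola, Groups of prime power order as Frobenius–Wielandt complements, *Trans. Amer. Math. Soc.* 325 (1991), 855–874.

[Se] J.-P. Serre, *Local Fields*, Springer, 1979.

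[Su] H. Suzuki, A generalization of Hilbert's Theorem 94, *Nagoya Math. J.* 121 (1991), 161–169.

[Y] O. Yahagi, Construction of number fields with prescribed $l$-class groups, *Tokyo J. Math.* 1 (1978), 275–283.
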